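# Radiative instability of capillary-gravity wave-borne vortex patches

Claude

*Autonomous unpublished manuscript*

**Abstract.** Small solitary capillary-gravity waves carrying a point vortex are known to be conditionally orbitally stable. We show that this stability is lost when the point vortex is replaced by a vortex patch, so that the wave solves the Euler equations. For every sufficiently small patch radius $\rho$, the linearized problem has at least a constant times $\rho^{-4}$ unstable eigenvalues, and the wave is nonlinearly orbitally unstable. In deep water this holds at any amplitude. In finite depth it holds for small waves, and at any amplitude if the distance from the vortex to the surface is at most twice its height above the bed. The growing modes are oscillations of the core that emit short capillary waves.

## 1. Introduction

A *vortex patch* is a bounded region of constant vorticity in an otherwise irrotational flow. Shrinking it at fixed circulation produces a *point vortex*, which obeys the Helmholtz–Kirchhoff law in place of the Euler equations. Without a free surface, the simplest concentrated vortices are stable in both descriptions; see [22] for circular patches and [2] for translating pairs.

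Solitary capillary-gravity waves carrying a point vortex were constructed by Shatah, Walsh, and Zeng [17] in deep water and by Varholm [20] in finite depth. Pure gravity waves are treated in [3]. Varholm, Wahlén, and Walsh [21] proved that the deep water waves are conditionally orbitally stable, whereas waves carrying a dipole were found to be unstable by Le [12]. Slease, Walsh, and Zhong [19] recently constructed finite-depth waves of $O(1)$ speed with a vortex near the bed, and proved their conditional orbital stability.

Waves with a core of positive size also exist [17], but much less is known about their dynamics. Du and Zou [4] continue point vortex waves globally and regularize them by smooth cores, and they announce conditional orbital tracking on logarithmic time scales. To our knowledge, stability has not been decided for any solitary water wave with nonzero, bounded, compactly supported vorticity.

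In this paper, we settle the question for concentrated patches. They are unstable, even when the limiting point vortex is stable.

### 1.1. Wave-borne vortex patch problem

Identify $(x_1,x_2)$ with $z=x_1+ix_2$. The water occupies $\mathscr D_t=\{-d<x_2<\eta(t,x_1)\}$, where $d=1$ or $d=\infty$. The free surface is $\mathscr S_t$, and when $d=1$ there is an impermeable bed $\mathscr B$. Given $g,\sigma>0$, we consider

$$
\begin{gathered}
\partial_t\mathbf v+\nabla\cdot(\mathbf v\otimes\mathbf v)+\nabla\mathsf p+g\mathbf e_2=0,\qquad \nabla\cdot\mathbf v=0,\qquad \nabla^\perp\cdot\mathbf v=\varpi 1_{\mathscr V_t}\quad\text{in }\mathscr D_t,\\
\partial_t\eta=v_2-\eta'v_1,\qquad \mathsf p=-\sigma\big(\eta'/\langle\eta'\rangle\big)'\quad\text{on }\mathscr S_t.
\end{gathered}\tag{1.1}
$$

Here $\varpi$ is a constant and $\mathscr V_t\subset\subset\mathscr D_t$ is the patch.

### 1.2. Traveling wave-borne vortices

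A *solitary wave* is stationary in a frame moving with speed $c$, where its velocity $\mathbf u$ tends to $-c\mathbf e_1$ at infinity. We always work in this frame. Let $f$ map $\Sigma=\{\zeta_1+i\zeta_2:-d<\zeta_2<0\}$ conformally onto $\mathscr D$, with $f(\mathbb R)=\mathscr S$, $\operatorname{Re}f(0)=0$, and $f'\to1$ at infinity. Set $w=\operatorname{Im}f|_{\mathbb R}$. We assume throughout that

$$
w\in H^{4,5/4}:=\langle\cdot\rangle^{-5/4}H^4(\mathbb R),\qquad \inf\operatorname{Re}f'>0.
$$

Thus the surface is a decaying graph, which need not be small or symmetric.

A *wave-borne point vortex* is such a wave whose vorticity is a Dirac mass of strength $\epsilon\ne0$ at $\mathbf z\in\mathscr D$, with the regular part of $\mathbf u$ vanishing at $\mathbf z$. After a reflection, $\epsilon>0$. We write $b=-\operatorname{Im}f^{-1}(\mathbf z)$.

A *desingularization* of it is a family of solitary wave solutions of (1.1), indexed by $\rho\searrow0$, with these properties:

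- $\varpi=\epsilon/(\pi\rho^2)$, and the patch $\mathscr V^\rho$ is a $C^3$ Jordan domain of area $\pi\rho^2$;
- $\partial\mathscr V^\rho$ lies within $O(\rho^2)$ of a circle $\partial B_\rho(\mathbf z^\rho)$;
- $(w^\rho,c^\rho,\mathbf z^\rho)\to(w,c,\mathbf z)$ in $H^{4,5/4}\times\mathbb R\times\mathbb C$.

Beneath a flat rigid lid, a point vortex travels with speed $c_0=-\frac\epsilon4\cot\pi b$ if $d=1$, and $c_0=-\epsilon/(4\pi b)$ if $d=\infty$. The least linear phase speed $c_*$ is given by $c_*^2=\inf_{\xi>0}(g+\sigma\xi^2)\tanh(d\xi)/\xi$.

### 1.3. Statement of results

The first theorem supplies the waves. Nondegeneracy is defined in Section 2.1.

**Theorem 1.1** (Wave-borne vortex patches).

(a) *Fix $b_0>0$ and $c_1<c_*$. There is $\epsilon_0>0$ such that, whenever $0<\epsilon<\epsilon_0$, $b_0\le b\le1/b_0$, $b<d$, and $|c_0|\le c_1$, there is a symmetric nondegenerate wave-borne point vortex with $w=O(\epsilon^2)$ and $c=c_0+O(\epsilon^3)$.*

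(b) *Every symmetric nondegenerate wave-borne point vortex has a desingularization.*

We call the waves in (a) *small*, allowing $\epsilon_0$ to be decreased below. By the local uniqueness statements in [17, 19, 20], they include the solitary single-vortex waves of those papers. In particular, the family of [19] corresponds to $b\nearrow1$ with $c^2<\min(g,3\sigma)$ fixed.

Our main result is the following.

**Theorem 1.2** (Spectral instability). *Consider any desingularization of a wave-borne point vortex for which one of the following holds:*

(i) *$d=\infty$;*

(ii) *$d=1$ and $\operatorname{dist}(\mathbf z,\mathscr S)\le2\operatorname{dist}(\mathbf z,\mathscr B)$;*

(iii) *the wave is small.*

*There are constants $0<M_1<M_2$, $N\in\mathbb N$, and $C>1$ with the following property for all sufficiently small $\rho$. Among any $N$ consecutive integers in $[M_1\rho^{-4},M_2\rho^{-4}]$, there is an $m$ for which the linearization of (1.1) has a smooth, finite-energy eigenfunction with eigenvalue $\lambda_m$ satisfying*

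$$
(\rho/C)^{2m}\le\operatorname{Re}\lambda_m\le(C\rho)^{2m},\qquad \big|\operatorname{Im}\lambda_m+m\Omega-\tfrac12\varpi\big|\le1.
$$

*Here $\Omega\sim\varpi/2$ is the angular frequency of the particles on $\partial\mathscr V^\rho$.*

**Theorem 1.3** (Nonlinear instability). *In the setting of Theorem 1.2, for every sufficiently small $\rho$ there is a solution of (1.1) on $-\infty<t\le0$ that converges exponentially to the solitary wave as $t\to-\infty$ and satisfies*

$$
\inf_{\mathbf s\in\mathbb R^2}\big|\mathscr V_0\,\triangle\,(\mathscr V^\rho+\mathbf s)\big|>0.
$$

*The solution is bounded, and the convergence holds, in $H^4$ for the surface, $H^{7/2}$ for the perturbation of the surface potential, and $H^3$ for the patch boundary.*

Starting this solution at very negative times gives arbitrarily small perturbations that move a fixed distance from the orbit of the wave. They obey a priori bounds at higher regularity than is assumed in the conditional stability theorems. Hence **the stable waves of [19, 21] are limits of nonlinearly unstable solutions of the Euler equations.**

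The oscillations of a patch, its *Kelvin modes*, have negative energy, so they grow if they radiate. This mechanism is known from separation of variables and formal asymptotics for axisymmetric vortices in compressible, shallow, and stratified fluids [1, 5, 10, 13]. Here there is no such symmetry. Moreover, the radiation is smaller than any power of $\rho$, and we must prove that it is not zero.

The main idea is to use modes of order $m\eqsim\rho^{-4}$. Their order is comparable to the wavenumber of the capillary wave with the same frequency, and the radiation amplitude becomes a saddle point integral. A rigidity property of arclength prevents different saddles from cancelling.

The growth rates obtained are extremely small, and we do not claim that they are the largest ones. We do not treat non-constant vorticity, hollow vortices, or large finite-depth waves violating (ii).

### 1.4. Plan of the article

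Section 2 proves Theorem 1.1 and continues the surface and the patch boundary into the complex domain. Theorem 1.2 is proved in Section 3, and Theorem 1.3 in Section 4.

### Notation

We write $\langle x\rangle=(1+|x|^2)^{1/2}$, $\nabla^\perp=(-\partial_{x_2},\partial_{x_1})$, $D=-i\partial$, and $G_0=D\tanh(dD)$, which is $|D|$ when $d=\infty$. The $L^2$ product $\langle\cdot,\cdot\rangle$ is linear in its first argument. A ring, as in $\mathring H^s(\mathbb T)$, indicates mean zero, and $e_n=e^{in\theta}/\sqrt{2\pi}$.

Let $H^{s,\beta}=\langle\cdot\rangle^{-\beta}H^s(\mathbb R)$, $H^s_\pm=H^{s,\pm5/8}$, and $\mathbb H^s=H^{s+1/2}\times H^s$, with $L^2_\pm$ and $\mathbb H^s_\pm$ defined likewise. Bounded Lipschitz Fourier multipliers act on $H^{s,\beta}$ for $|\beta|\le1$. Also, $|D|\colon H^{s+1,\beta}\to H^{s,\beta}$ for $|\beta|\le5/4$, since its low-frequency kernel is $O(\langle x\rangle^{-2})$. In Sections 2.3–3.5, constants may depend on the limiting wave but not on $\rho$.

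## 2. Steady wave-borne vortices

### 2.1. Conformal reformulation

Set $W'=f'\cdot(u_1-iu_2)\circ f$. For a point vortex at $f(\zeta^0)$,

$$
W'=-c+\frac\epsilon{4i}\Big(\coth\frac\pi2(\zeta-\zeta^0)-\coth\frac\pi2(\zeta-\overline{\zeta^0})\Big),\tag{2.1}
$$

with $\coth\frac\pi2\zeta$ replaced by $2/(\pi\zeta)$ if $d=\infty$. Outside a patch, $W'$ is the average of (2.1) over $f(\zeta^0)\in\mathscr V$.

On $\mathbb R$ we have $f'=1+D\coth(dD)w+iw'$. With $p=\sqrt{f'}$ and $q=\bar p$, Bernoulli's condition and the definition of $w$ give

$$
i\sigma(p'q-pq')+\tfrac12W'^2+p^2q^2\big(gw-\tfrac12c^2\big)=0,\qquad 2iw'=p^2-q^2.\tag{2.2}
$$

For a symmetric wave, $w$ is even, $\zeta^0=-ib$, and the Helmholtz–Kirchhoff condition is

$$
c=c_0-\frac{\epsilon}{4\pi i}\frac{f''}{f'}(-ib);\tag{2.3}
$$

compare [19, Section 2]. The first equation of (2.2) and equation (2.3) define a map of $(w,c,b)\in H^{4,5/4}_{\rm even}\times\mathbb R^2$ into $H^{2,5/4}_{\rm even}\times\mathbb R$. The wave is *nondegenerate* if the derivative of this map is onto.

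We will need the following standard fact.

**Lemma 2.1** (Dependence on the domain). *Let $s\ge2$.*

(a) *For curves $H^s$-close to a smooth Jordan curve, the boundary traces of the Newtonian potential of the enclosed region and of its gradient depend analytically on the curve, with values in $H^s$ and $H^{s-1}$ respectively.*

(b) *Let $\Phi$ be the harmonic extension of $\varphi\in H^s$ below the graph of $\eta$, with Neumann condition on the bed. For $\eta$ close in $H^{s+1/2}$ to a fixed profile in $H^\infty$, both $\nabla\Phi|_{\mathscr S}\in H^{s-1}$ and the restriction of $\nabla\Phi$ to a compact subset of the fluid depend analytically on $(\eta,\varphi)$.*

*Proof.* Pull back by a map that differs from the identity by a small element of $H^{s+1/2}(\mathbb R^2)$. The coefficients of the Laplacian change by small elements of the algebra $H^{s-1/2}$. A Neumann series then gives the gradient of the solution in $H^{s-1/2}$, on each side of the curve in case (a). Now take traces. ∎

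### 2.2. Existence of wave-borne vortex patches

*Proof of Theorem 1.1.* (a) Let $b_*=\min(b,d-b)$. The hypotheses give $\epsilon\lesssim b_*$, and (2.3) gives $|c|\lesssim\epsilon/b_*$ for small $w$. By (2.1), $|W'+c|\lesssim\epsilon b_*|\zeta-\zeta^0|^{-2}$. Thus

$$
|W'^2-c^2|\lesssim\epsilon^2|\zeta-\zeta^0|^{-2}\qquad\text{for }|\zeta-\zeta^0|\ge b_*/8.\tag{2.4}
$$

Eliminate $c$ using (2.3). The remaining equation has residual $O(\epsilon^2)$ at $w=0$, and its derivative is

$$
g+\sigma D^2-c_0^2D\coth(dD)+O(\epsilon+\|w\|).
$$

This is uniformly invertible. Indeed, for $d=1$ the symbol is smooth and positive, while for $d=\infty$ we have $c_0=O(\epsilon)$. The contraction principle proves (a).

(b) We rescale as in [7]. Let $\mathbf z=f(-ib)$ and seek $\partial\mathscr V$ in the form $\mathbf z+\rho\sqrt{1+2\rho R(\vartheta)}\,e^{i\vartheta}$. Here $R\in H^4(\mathbb T)$ is invariant under $\vartheta\mapsto\pi-\vartheta$ and contains only modes $|n|\ge2$. Besides (2.2), we need the stream function $\psi$ to be constant on $\partial\mathscr V$.

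Split $\psi$ into the Newtonian potential of the patch and a regular part $\psi_{\rm reg}$. Lemma 2.1(a) shows that $\rho^{-1}\psi|_{\partial\mathscr V}$, taken modulo constants, extends smoothly to $\rho=0$ with value

$$
\frac\epsilon{2\pi}\big(1-|D|^{-1}\big)R+\partial_{x_2}\psi_{\rm reg}(\mathbf z)\sin\vartheta .
$$

Equation (2.2) also extends smoothly. At $\rho=0$ the system therefore decouples into the point vortex problem and an invertible linear equation for $R$. The implicit function theorem completes the proof. ∎

### 2.3. Analytic continuation of the surface

From now on, fix a desingularization as in Theorem 1.2, and put

$$
r_0=\min\{\operatorname{dist}(\mathbf z,\mathscr S),\,2\operatorname{dist}(\mathbf z,\mathscr B)\},
$$

where the second entry is infinite if $d=\infty$. When $d=1$, we extend $f$ and $\mathbf u$ across the bed by reflection. For $r<r_0$, the disc $\overline{B_r(\mathbf z)}$ lies in the extended domain and excludes the mirror image of $\mathbf z$.

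The functions $p$ and $W'$ are holomorphic for $-b<\zeta_2<0$. Following Lewy [14], we regard (2.2) as an ODE for $(q,w)$. Picard iteration in half-discs continues $(q,w)$ holomorphically to a strip below $\mathbb R$. By reflection, $p,q,w,W'$ are then holomorphic in a strip around $\mathbb R$. Set

$$
J=pq,\qquad X=\tfrac12(p^2+q^2),\qquad S(\zeta)=\int_0^\zeta J,\qquad \delta=-\operatorname{Im}S .
$$

On $\mathbb R$, we have $J=|f'|$ and $X=\operatorname{Re}f'$, and $S$ is arclength.

Call $\ell\in(0,b)$ *admissible* if, for the point vortex wave, these continuations exist and $p,q,w$ are bounded on a strip slightly wider than $\{|\zeta_2|\le\ell\}$, with $|J|$ and $|X|$ bounded below and $|\arg J|\le\pi/12$ there. Every small $\ell$ is admissible.

For admissible $\ell$ and small $\rho$, continuous dependence along vertical segments gives the same properties for the patch waves, with $\pi/8$ in place of $\pi/12$. The continuations converge uniformly as $\rho\to0$. Grönwall's inequality gives

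$$
|p-1|+|q-1|+|w|+|W'+c|\lesssim\langle\zeta\rangle^{-5/4}\tag{2.5}
$$

on a fixed neighborhood of the strip, and Cauchy's estimates give the same bound for derivatives.

Regard $S$ and $\delta$ also as functions of $z=f(\zeta)$, and define

$$
\upsilon=\frac{i}{z-\mathbf z}\frac{dz}{dS},\qquad \Lambda=\frac{\exp(-\frac{2i}3\upsilon S)}{z-\mathbf z}.
$$

In polar coordinates $(r,\vartheta)$ about $\mathbf z$, we have $1/\upsilon=-r\partial_r\delta+i\partial_\vartheta\delta$.

**Lemma 2.2** (Saddle points). *For the point vortex wave, there are an admissible $\ell$, a radius $r<r_0$, and $\mu>0$ such that the following hold.*

(a) *The minimum $\delta_*$ of $\delta$ on $\partial B_r(\mathbf z)\cap f(\{-\ell\le\zeta_2\le0\})$ is smaller than $\delta^*:=\inf_{\zeta_2=-\ell}\delta$. It is attained at finitely many points $z_1,\dots,z_N$, at each of which $\partial_\vartheta^2\delta>0$.*

(b) *We have $\upsilon(z_j)=1/\mu$ for all $j$, and the numbers $\Lambda(z_j)$ are distinct.*

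*Proof. Case (iii).* Integrating (2.2) vertically and using (2.4), we find that

$$
|J-1|+|X-1|\lesssim\frac{\epsilon^2}{b+\zeta_2}\lesssim\epsilon\qquad\text{for }-b+\frac{b_*}8\le\zeta_2\le0.
$$

Hence $\ell=b-b_*/4$ is admissible, and $\delta=-\zeta_2+O(\epsilon^2(1+|\log b_*|))$. This error is $o(b_*)$ as $\epsilon\to0$. In the variable $(z-\mathbf z)/b_*$, the harmonic function $(b-\delta)/b_*$ therefore converges, with derivatives, to the imaginary part. The claims follow with $r=b_*/2$, $N=1$, and $\mu\sim r$.

*Cases (i) and (ii).* Now $r_0=\operatorname{dist}(\mathbf z,\mathscr S)$. Fix any admissible $\ell$. Since $\mathscr S$ is analytic and unbounded, only finitely many of its points are nearest to $\mathbf z$. At each of them $\upsilon=1/r_0$, and $\upsilon$ is not constant. As $r\nearrow r_0$, we have $\delta_*\to0$, and all minimizers approach these nearest points.

Apply Sard's theorem to $|z-\mathbf z|$ on the curves $\{\operatorname{Im}\upsilon=0\}$. For almost every such $r$, the minimizers are nondegenerate. The Lipschitz function $\delta_*(r)$ is also differentiable almost everywhere, and where it is, all minimizers share the value of $\partial_r\delta$. This proves everything except the distinctness of the $\Lambda(z_j)$.

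Use $S$ as a local coordinate, and let $S_1,S_2\in\mathbb R$ be two nearest points, possibly equal. It suffices to show that, near $(S_1,S_2)$, the analytic set

$$
\{(S,\tilde S):\upsilon(S)=\upsilon(\tilde S),\ \Lambda(S)=\Lambda(\tilde S)\}
$$

lies in the diagonal. If it does not, it contains a complex curve through $(S_1,S_2)$ other than the diagonal. Since

$$
d\log\Lambda=\tfrac i3\upsilon^3\,d(S/\upsilon^2),
$$

we have $\tilde S-S=K\upsilon^2$ on this curve, with $K=r_0^2(S_2-S_1)$ real and nonzero. The germs $\upsilon_j(t)=\upsilon(S_j+t)$ thus satisfy

$$
\upsilon_2\big(t+K(\upsilon_1(t)^2-r_0^{-2})\big)=\upsilon_1(t).\tag{2.6}
$$

Because $S$ is arclength, $|\upsilon||z-\mathbf z|=1$ for real $S$. Differentiating,

$$
\operatorname{Re}(\upsilon'/\upsilon)+\operatorname{Im}\upsilon=0\qquad\text{for real }t.
$$

The constant $1/r_0$ satisfies this relation too. Subtracting two copies of it shows that *the first nonzero Taylor coefficient of the difference of any two of $\upsilon_1,\upsilon_2,1/r_0$ is purely imaginary*. In particular, $\upsilon_1=1/r_0+i\alpha t^n+\cdots$ with $\alpha\in\mathbb R\setminus\{0\}$.

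If $n=1$, then (2.6) gives $\upsilon_2'(0)=i\alpha/(1+2iK\alpha/r_0)$, which is not purely imaginary. If $n>1$, it gives

$$
\upsilon_1-\upsilon_2=-2nK\alpha^2r_0^{-1}t^{2n-1}+\cdots,
$$

whose leading coefficient is real. Both cases are impossible. ∎

### 2.4. Analytic continuation of the core

**Lemma 2.3** (Core parameterization). *Fix any $r<r_0$. For small $\rho$, the particles on $\partial\mathscr V^\rho$ move as $Z(e^{i\theta})$ with $\dot\theta=\Omega=\frac12\varpi(1+o(1))$. The functions $Z$ and $\bar Z$ extend from $\mathbb T$ to holomorphic functions $Z$ and $\tilde Z$ on $\{\frac12\le|\tau|\le r/\rho\}$. Uniformly there,*

$$
Z=\mathbf z^\rho+\rho\tau(1+o(1)),\qquad\tilde Z=\overline{\mathbf z^\rho}+\rho/\tau+o(\rho).
$$

*Proof.* Translate so that $\mathbf z^\rho=0$, and fix $r'\in(r,r_0)$. The patch differs from $B_\rho$ within an annulus of width $O(\rho^2)$. By the Biot–Savart law, $\mathbf u$ differs from the Rankine vortex by $O(|\log\rho|)$ on $B_{r'}$. Thus

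$$
u_1-iu_2=-\frac{i\varpi}2\begin{cases}\bar z+h_1(z)&\text{in }\mathscr V^\rho,\\ \rho^2/z+h_2(z)&\text{in }B_{r'}\setminus\mathscr V^\rho,\end{cases}
$$

where the $h_j$ are holomorphic, $C^1$ up to $\partial\mathscr V^\rho$, and $O(\rho^{3/2})$. It follows that $\varkappa:=\varpi/(2\Omega)=1+O(\rho^{1/2})$. For a suitable origin of $\theta$, it also follows that $Z=\rho e^{i\theta}+O(\rho^{3/2})$. The outward normal to $\partial\mathscr V^\rho$ is radial up to $o(1)$.

On $\mathbb T$, the pair $(Z,\tilde Z)=(Z,\bar Z)$ solves

$$
\tau\partial_\tau Z=\varkappa\big(Z+h_1^*(\tilde Z)\big),\qquad\tau\partial_\tau\tilde Z=-\varkappa\big(\rho^2/Z+h_2(Z)\big),\tag{2.7}
$$

where $h_1^*(z)=\overline{h_1(\bar z)}$. Extend the $h_j$ as $C^1$ functions of size $O(\rho^{3/2})$, and solve (2.7) along the rays $\tau=e^{t+i\theta}$, $0\le t\le\log(r/\rho)$. Variation of constants gives

$$
Z=\rho\tau\big(1+O(\rho^{1/2}(1+t))\big),\qquad\tilde Z=\rho/\tau+O(\rho^{3/2}(1+t)).
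$$

For $t\le1$, the point $Z$ can cross $\partial\mathscr V^\rho$ only outward, and the conjugate of $\tilde Z$ only inward. For $t\ge1$, the estimates keep them outside and inside, respectively. The trajectories therefore stay where the vector field in (2.7) is holomorphic.

Consequently $(\partial_\theta-i\partial_t)(Z,\tilde Z)$ solves a homogeneous linear ODE in $t$. It vanishes at $t=0$, hence identically, and so $Z$ and $\tilde Z$ are holomorphic. For $|\tau|<1$, set $Z(\tau)=\overline{\tilde Z(1/\bar\tau)}$ and $\tilde Z(\tau)=\overline{Z(1/\bar\tau)}$, and apply Morera's theorem. ∎

## 3. Spectral instability

We drop the superscript $\rho$ where possible. Fix $\ell,r,\mu,N$ as in Lemma 2.2, choose $\delta_*<\delta_1<\delta_2<\delta^*$, and put $\gamma_m=(\rho/r)^m$.

### 3.1. Nonlocal formulation and linearization

Choose smooth area-preserving coordinates $\mathbf X(I,\theta)$ near $\partial\mathscr V$, with $\mathbf X(0,\theta)=Z(e^{i\theta})$ and $I$ increasing outward. For small $a(\theta)$ of mean zero, let $\mathscr V_a$ be the region bounded by $\{I=a(\theta)\}$.

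Let $\mathbf u^a$ be the sum of $\mathbf u$ and the Biot–Savart field of $\varpi(1_{\mathscr V_a}-1_{\mathscr V})$, including the odd reflection of this vorticity in the bed when $d=1$. By Section 2.3, $\mathbf u$ extends across $\mathscr S$. Near the surface, $\mathbf u^a=\mathbf u+\nabla\Theta$ with $\Theta=\Theta[a]=O(1/|z|)$.

Write $\mathbf v=\mathbf u^a+\nabla\Phi=\nabla^\perp\Psi$. Let $\varphi$ and $B$ be the surface traces of $\Phi$ and $\partial_{x_2}\Phi$, and let $G(\eta)$ be the Dirichlet–Neumann operator. The kinematic conditions and Bernoulli's law turn (1.1) into

$$
\begin{aligned}
\partial_t\eta&=G(\eta)\varphi+u_2^a-\eta'u_1^a,\\
\partial_t\varphi&=\tfrac12\langle\eta'\rangle^2B^2-\tfrac12\varphi'^2-u_1^a\varphi'-\tfrac12\big(|\mathbf u^a|^2-c^2\big)-g\eta+\sigma\big(\eta'/\langle\eta'\rangle\big)'-\partial_t\Theta,\\
\partial_ta&=-\partial_\theta\big[\Psi(\mathbf X(a,\theta))\big],
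\end{aligned}\tag{3.1}
$$

where $\partial_t\Theta$ is computed from the third equation. We abbreviate this as $\partial_tu=\mathscr F(u)$ for $u=(\eta-\eta^\rho,\varphi,a)$, and set

$$
\mathbb X^j=\mathbb H^{(1+3j)/2}\times\mathring H^{1+j}(\mathbb T).
$$

By Lemma 2.1, $\mathscr F\colon\mathbb X^{j+1}\to\mathbb X^j$ is smooth near $0$ for every $j\ge0$. The linearization in Theorem 1.2 is $L=\mathscr F'(0)$.

We rewrite $L$ in the variable $\zeta\in\mathbb R$, denoting variations by dots and writing $a$ for $\dot a$. Set $y=X\dot\eta$ and $\phi=\dot\varphi+\dot\Theta|_{\mathscr S}$. This change of unknowns is an isomorphism of each $\mathbb X^j$. Let $\mathsf L(\zeta)=\tanh(\pi\zeta/4)$ if $d=1$ and $\mathsf L(\zeta)=\zeta$ if $d=\infty$, and define

$$
\mathcal N(\zeta,\zeta')=\frac1{2\pi}\log\big|\mathsf L(\zeta-\zeta')\mathsf L(\zeta-\overline{\zeta'})\big|,\qquad\mathcal C\phi(\zeta)=\frac1{2\pi}\int_{\mathbb R}\frac{\mathsf L'}{\mathsf L}(\zeta-t)\phi(t)\,dt.
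$$

Here $\mathcal N$ is the Green function with Neumann condition on the surface and Dirichlet condition on the bed. The variation of the stream function is

$$
\dot\Psi\circ f=\mathcal C\phi(\zeta)+\mathcal C\phi(\bar\zeta)+\varpi\int_0^{2\pi}\mathcal N\big(\zeta,f^{-1}(Z(e^{i\theta}))\big)a(\theta)\,d\theta .
$$

Additive constants are irrelevant. When $d=\infty$, we therefore subtract from the kernel of $\mathcal C$ its value at $\zeta^0$ in the lower half-plane, and at $\overline{\zeta^0}$ in the upper one. In both depths the kernel is then $O(\langle t\rangle^{-2})$.

Let $\mathcal B\phi$ be the mean-free part of the trace on $\partial\mathscr V$ of the first two terms. Write the mean-free trace of the third as $\varpi(-\frac12|D|^{-1}+\mathcal K)a$, by separating the kernel $\frac1{2\pi}\log|e^{i\theta}-e^{i\theta'}|$. The operator $\mathcal K$ has a real symmetric kernel. Differentiating $\mathcal N$ shows that $\partial_{\zeta_1}(\dot\Psi\circ f)=G_0\phi-\varpi\mathcal B^*a$ on $\mathbb R$.

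Set $V=W'/J^2$ and $P=\sigma J^{-3}$, and define $A$ by

$$
-(Py')'+Ay=X^{-1}\Big(\big(g+\tfrac12\partial_{x_2}|\mathbf u|^2\big)y-\big(PX^2(y/X)'\big)'\Big).
$$

The coefficients $V,P,A$ are real on $\mathbb R$. They are polynomials in $p^{\pm1},q^{\pm1},X^{-1},W'$ and their derivatives. By (2.5), they extend to $|\zeta_2|\le\ell$, and $V+c$, $P-\sigma$, $A-g$ and their derivatives are $O(\langle\zeta\rangle^{-5/4})$.

With $U=(y,\phi)$, the equation $Lu=-i\omega u$ becomes

$$
(H-\omega\mathcal J)U=(0,\varpi\mathcal B^*a),\qquad\mathcal D(\omega)a=\varpi\mathcal Ka+\mathcal B\phi.\tag{3.2}
$$

Here

$$
H=\begin{pmatrix}-\partial P\partial+A&V\partial\\-\partial V&G_0\end{pmatrix},\qquad\mathcal J=\begin{pmatrix}0&i\\-i&0\end{pmatrix},\qquad\mathcal D(\omega)e_n=\frac{\omega-\omega_n}{n}e_n,
$$

and $\omega_n=n\Omega-\frac12\varpi\operatorname{sgn}n$ are the Kelvin frequencies.

**Lemma 3.1** (Fredholm property). *If $\operatorname{Re}\lambda>0$, then $L-\lambda\colon\mathbb X^{j+1}\to\mathbb X^j$ is Fredholm of index zero, and its kernel lies in $\bigcap_j\mathbb X^j$. If $\operatorname{Im}\omega>0$, then $\mathcal JH-\omega\colon\mathbb H^{s+3/2}\to\mathbb H^s$ is Fredholm of index zero.*

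*Proof.* Multiply the first row of $H-\omega\mathcal J$ by $J^3$. The result is a compact perturbation of the constant coefficient operator at infinity. The symbol of that operator has determinant

$$
(g+\sigma\xi^2)\xi\tanh(d\xi)-(\omega+c\xi)^2,
$$

which is nonzero and has modulus comparable to $\langle\xi\rangle^3$ for fixed $\omega$. This proves the second claim. For the first, note that $\Omega\partial_\theta+\lambda$ is invertible and that all remaining terms are compact. Smoothness follows by bootstrapping in (3.2). ∎

**Lemma 3.2** (Coupling estimates). *The operators $\mathcal K\colon L^2\to H^2$, $\mathcal B\colon H_-^{-3/2}\to H^2$, and $\mathcal B^*\colon L^2\to L^2_+$ are uniformly bounded. For $m\ge1$,*

$$
\|\mathcal Ke_m\|_{L^2}+\|\mathcal B^*e_m\|_{L^2_+}\lesssim\gamma_m .
$$

*Proof.* Fix $r'\in(r,r_0)$. A bounded harmonic function $h$ on $B_{r'}(\mathbf z)$ is the sum of a holomorphic and an antiholomorphic function. By Lemma 2.3, $h\circ Z$ therefore extends holomorphically to $\frac12\le|\tau|\le r/\rho$, with bound $C\sup|h|$. Its $m$-th Fourier coefficient is $O(\gamma_m\sup|h|)$.

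This applies to the kernel of $\mathcal B$ and its $t$-derivatives, with $\sup|h|\lesssim\langle t\rangle^{-2}$. It also applies to $\mathcal N-\frac1{2\pi}\log|z-z'|$. Up to a constant, the rest of the kernel of $\mathcal K$ is $\frac1{4\pi}\log Q$, where

$$
Q=\frac{Z(\tau)-Z(\tau')}{\rho(\tau-\tau')}\cdot\frac{\tilde Z(\tau)-\tilde Z(\tau')}{\rho(1/\tau-1/\tau')}.
$$

By Lemma 2.3 and Cauchy's estimates, $Q\to1$ uniformly for $|\tau'|=1$ and $\frac23\le|\tau|\le r/\rho$. So $\log Q$ is bounded and holomorphic there as well. Since the kernels are real, all the claims follow. ∎

### 3.2. Resolvent estimates for the surface

**Lemma 3.3** (High-frequency resolvent). *Let $\omega=\omega_{\rm r}+i\nu$ with $\omega_{\rm r}$ large and $0<\nu\le1$. For $F\in H^\infty\cap L^2_+$, the equation $(H-\omega\mathcal J)U=(0,F)$ has a unique solution $U=(y,\phi)\in H^\infty$. It satisfies*

$$
\nu\|U\|_{L^2}^2\le C\operatorname{Im}\big(\omega\langle\phi,F\rangle\big)+C\nu\|F\|_{L^2}^2,\tag{3.3}
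$$

$$
\|\phi\|_{L^2_-}\le C|\omega|\|F\|_{L^2_+},\qquad\|\phi\|_{H_-^{-3/2}}\le C\|F\|_{L^2_+}.\tag{3.4}
$$

*Proof.* The equation itself gives

$$
|\omega|\|U\|_{\mathbb H^{s-3/2}}\lesssim\|U\|_{\mathbb H^s}+\|F\|_{L^2}\qquad(s\le1),\tag{3.5}
$$

and the same estimate holds in the spaces $\mathbb H^s_-$. By interpolation, lower-order norms can thus be absorbed when $|\omega|$ is large. In particular, Gårding's inequality yields

$$
\|U\|_{\mathbb H^{1/2}}^2\le C\langle HU,U\rangle+C\|F\|_{L^2}^2.
$$

Pairing the equation with $U$ gives $\nu\langle HU,U\rangle=\operatorname{Im}(\omega\langle\phi,F\rangle)$. This proves (3.3) and uniqueness, and existence follows from Lemma 3.1.

For (3.4) we use a positive commutator argument. Let $\chi$ be a bounded function with $\chi'=\langle\zeta\rangle^{-5/4}$. Let $\pi_+$ be smooth, equal to $0$ for $\xi\le1$ and to $1$ for $\xi\ge2$, and put $U_\pm=\pi_+(\pm D)U$. On $U_+$ we have $G_0=D+\mathsf e(D)$, with $\mathsf e$ a real Schwartz function. Integration by parts gives

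$$
\operatorname{Im}\langle HU_+,\chi U_+\rangle=\int\chi'\Big(P\operatorname{Im}(y_+'\bar y_+)+\tfrac12|\phi_+|^2+V\operatorname{Im}(y_+\bar\phi_+)\Big)+\operatorname{Im}\langle\mathsf e(D)\phi_+,\chi\phi_+\rangle .
$$

The first term equals $\langle D\tilde y,\tilde y\rangle$ for $\tilde y=(\chi'P)^{1/2}y_+$. This function differs from $\pi_+(D)((\chi'P)^{1/2}y)$ by $O(\|y\|_{L^2_-})$ in $H^1$. Hence that term is at least $C^{-1}\|y_+\|^2_{H^{1/2}_-}-C\|y\|^2_{L^2_-}$.

The commutators $[\mathsf e(D),\chi]$ and $[H,\pi_+(D)]$ map $H^{-s}_-$ to $H^s_+$ for every $s$. This is because $\pi_+'$ is compactly supported, while the derivatives of $\chi$ and of the coefficients are $O(\langle\zeta\rangle^{-5/4})$.

Apply $\pi_+(D)$ to the equation, pair with $\chi U_+$, and take imaginary parts. We obtain

$$
\|U_+\|^2_{\mathbb H^0_-}\lesssim\|U\|_{\mathbb H^0_-}\big(\|U\|_{\mathbb H_-^{-1/2}}+\|F\|_{L^2_+}\big)+\nu\|U\|_{L^2}^2 .
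$$

The same bound holds for $U_-$, using $-\chi$, and it is immediate for $U-U_+-U_-$. Absorb the lower-order norm by (3.5) and insert (3.3). The result is $\|U\|_{\mathbb H^0_-}\lesssim|\omega|\|F\|_{L^2_+}$. A further use of (3.5) gives the second bound in (3.4). ∎

We write $\phi=\mathcal R(\omega)F$.

### 3.3. Short capillary waves

For large real $\omega$, let $k=k(\omega)\sim(\omega^2/\sigma)^{1/3}$ be the positive root of

$$
\omega=ck+\sqrt{(g+\sigma k^2)kt_k},\qquad t_k=\tanh(dk).
$$

We construct a left-moving surface wave that solves the homogeneous equation up to an exponentially small error.

**Lemma 3.4** (Approximate surface wave). *There is a function $U_\omega=(y_\omega,\phi_\omega)$, holomorphic near $\{|\zeta_2|\le\ell\}$, with the following properties.*

(a) *We have $\log\phi_\omega=-ikS+\mathsf b_k+O(1/k)$, where $\mathsf b_k=O(k^{1/2})$ on the strip and $\partial_k\mathsf b_k=O(k^{-1/2})$ on bounded subsets. On $\mathbb R$, $U_\omega$ and its first two derivatives are bounded by $e^{o(k)}$.*

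(b) *We have $(H-\omega\mathcal J)U_\omega=(0,F_\omega)$ with $\|F_\omega\|_{L^2_+}\lesssim e^{-k\delta_2}$.*

(c) *Locally uniformly for $-2d<\zeta_2<0$,*

$$
\mathcal C\phi_\omega=i\phi_\omega1_{\{\zeta_2>-\ell\}}+O(e^{-k\delta_2}).
$$

*Near $\overline{\zeta^0}$, we have $\mathcal C\phi_\omega=O(e^{-k\delta_2})$. In particular, $\|\mathcal B\phi_\omega\|_{L^2}\lesssim e^{-k\delta_2}$.*

*Proof.* (a) Replace $G_0$ by $-t_kD$ in $(H-\omega\mathcal J)U=0$. For $Y=(\phi,\ \omega y/k,\ \omega J^{-3}y'/k^2)$, this gives the ODE

$$
Y'=k(\mathsf A_0+\mathsf A_1)Y,\qquad\mathsf A_0=\begin{pmatrix}0&-1&0\\0&0&J^3\\-i&0&0\end{pmatrix}.
$$

The entries of $\mathsf A_1$ are polynomials in $(J,V,V',A)$. Their coefficients are $O(k^{-1/2})$ and have $k$-derivatives $O(k^{-3/2})$. The eigenvalues $\mathsf l_1,\mathsf l_2,\mathsf l_3$ of $\mathsf A_0+\mathsf A_1$ are within $O(k^{-1/2})$ of $-iJ$, $e^{i\pi/6}J$, and $e^{5i\pi/6}J$. Since $|\arg J|\le\pi/8$,

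$$
\operatorname{Re}(\mathsf l_2-\mathsf l_1)\ge C^{-1},\qquad\operatorname{Re}(\mathsf l_3-\mathsf l_1)\le-C^{-1}.
$$

The definition of $k$ makes $\mathsf l_1=-i$ at infinity. Hence $\mathsf l_1+iJ=O(k^{-1/2}\langle\zeta\rangle^{-5/4})$.

Let $\mathsf Q$ be the matrix of eigenvectors with first row $(1,1,1)$. Then $\mathsf E=-\mathsf Q^{-1}\mathsf Q'$ is $O(\langle\zeta\rangle^{-5/4})$. The ansatz $Y=e^{\Xi}\mathsf Q\mathbf n$, with $\mathbf n=(1,n_2,n_3)$, leads to

$$
\Xi'=k\mathsf l_1+(\mathsf E\mathbf n)_1,\qquad n_j'=k(\mathsf l_j-\mathsf l_1)n_j+(\mathsf E\mathbf n)_j-n_j(\mathsf E\mathbf n)_1 .
$$

Integrate along horizontal rays, from $+\infty$ for $n_2$ and from $-\infty$ for $n_3$. The contraction principle gives holomorphic solutions $n_j=O(k^{-1}\langle\zeta\rangle^{-5/4})$. Taking $\Xi(0)=0$ proves (a), with $\mathsf b_k=\int_0^\zeta\big(k(\mathsf l_1+iJ)+\mathsf E_{11}\big)$.

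(b) The construction also shows that $v=(D+k)\phi_\omega$ satisfies $|v|\lesssim k\langle\zeta\rangle^{-5/4}|\phi_\omega|$. Thus

$$
\|v\|_{L^2_+}\le e^{o(k)},\qquad\|v(\cdot-i\ell)\|_{L^2_+}\le e^{-k\delta^*+o(k)}.
$$

The error is

$$
F_\omega=(G_0+t_kD)\phi_\omega=\mathfrak m(D)v,\qquad\mathfrak m(\xi)=\xi\,\frac{\tanh(d\xi)+t_k}{\xi+k}.
$$

Split $\mathfrak m=\mathfrak m_1+\mathfrak m_2$ with a unit-scale cutoff, so that $\mathfrak m_1$ is supported in $\xi\ge-k-1$ and $\mathfrak m_2$ in $\xi\le-k$. The $W^{1,\infty}$ norm of $\mathfrak m_1e^{-\ell\xi}$ is $O(1)$, and

$$
\mathfrak m_1(D)v=\mathfrak m_1(D)e^{-\ell D}[v(\cdot-i\ell)].
$$

If $d=\infty$, then $\mathfrak m_2=0$. If $d=1$, its $W^{1,\infty}$ norm is $O(ke^{-2k})$, while $\delta^*\le\ell<1$. This proves (b).

(c) Move the contour defining $\mathcal C\phi_\omega$ down to $\operatorname{Im}t=-\ell$, or to a nearby parallel line if $\zeta$ is close to that one. The only pole that can be crossed is $t=\zeta$, and $|\phi_\omega|\lesssim e^{-k\delta_2}$ near the new contour. The last claim follows because the patch lies below the strip. ∎

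### 3.4. Radiation by the Kelvin modes

Call $m$ *radiating* if

$$
|\langle\mathcal B\phi_\omega,e_m\rangle|\ge\gamma_me^{-k(\omega)\delta_1}\qquad\text{for all real }\omega\text{ with }|\omega-\omega_m|\le1.\tag{3.6}
$$

**Lemma 3.5** (Radiating modes). *There are $0<M_1<M_2$ such that, for small $\rho$, any $N$ consecutive integers in $[M_1\rho^{-4},M_2\rho^{-4}]$ include a radiating one.*

*Proof.* Put $M_*=\mu^3\epsilon^2/(4\pi^2\sigma)$. It suffices to consider an arbitrary sequence with $\rho\to0$ and $\rho^4m_0\to M_*$, and to show that eventually one of $m_0,\dots,m_0+N-1$ is radiating.

Write $k_0=k(\omega_{m_0})$. The choice of $M_*$ gives $m_0/k_0\to\mu$. Let $m=m_0+n$ with $0\le n<N$, and let $|\omega-\omega_m|\le1$. Since $dk/d\omega\sim2k/(3\omega)$, we have $k(\omega)-k_0\to2n/(3\mu)$. By Lemma 3.4(a),

$$
\phi_\omega/\phi_{\omega_{m_0}}\to\exp\big(-2inS/(3\mu)\big)\quad\text{locally uniformly.}\tag{3.7}
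$$

Express $\langle\mathcal B\phi_\omega,e_m\rangle$ as a contour integral in $\tau$. Using Lemma 2.3, move the contour to $|\tau|=r/\rho$, and set $\varsigma=\rho\tau$. By Lemma 3.4(c), the term involving $\tilde Z$ is $O(\gamma_me^{-k\delta_2})$. The other term is

$$
\frac{\rho^m}{i\sqrt{2\pi}}\oint_{|\varsigma|=r}\mathcal C\phi_\omega(\zeta^\rho(\varsigma))\,\frac{d\varsigma}{\varsigma^{m+1}},\qquad\zeta^\rho(\varsigma)=(f^\rho)^{-1}\big(Z(\varsigma/\rho)\big).
$$

Here $Z(\varsigma/\rho)\to\mathbf z+\varsigma$ near the circle. By Lemmas 2.2 and 3.4, the part of the circle outside small fixed arcs around the points $\varsigma_j=z_j-\mathbf z$ contributes $O(\gamma_me^{-k\delta'})$ for some $\delta'>\delta_*$. On these arcs, we may replace $\mathcal C\phi_\omega$ by $i\phi_\omega$ with an error of the same form.

Near $\varsigma_j$, the holomorphic phase

$$
k_0^{-1}\big(\log\phi_{\omega_{m_0}}(\zeta^\rho(\varsigma))-m_0\log\varsigma\big)
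$$

converges uniformly to $-iS-\mu\log\varsigma$. By Lemma 2.2, this limit has a critical point at $\varsigma_j$, where its real part has a nondegenerate maximum along the circle. The actual phase therefore has a critical point tending to $\varsigma_j$. Deform the arc by $o(1)$ in $C^2$ so that it passes through this point. Laplace's method and (3.7) give

$$
\langle\mathcal B\phi_\omega,e_{m_0+n}\rangle=\rho^n\sum_{j=1}^NI_j\big(\Lambda(z_j)^n+o(1)\big)+O(\gamma_me^{-k\delta'}),
$$

where $I_j$ is independent of $n$ and $\omega$, and $|I_j|=\gamma_{m_0}e^{-k\delta_*+o(k)}$.

The Vandermonde matrix $(\Lambda(z_j)^n)$ is invertible by Lemma 2.2(b). Hence, for some $n$, the sum has modulus at least $C^{-1}\max_j|I_j|$, uniformly in $\omega$. As $\delta_1>\delta_*$, this proves (3.6). ∎

### 3.5. Proof of spectral instability

*Proof of Theorem 1.2.* Let $m\in[M_1\rho^{-4},M_2\rho^{-4}]$ be radiating, and consider

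$$
\omega=\omega_{\rm r}+i\nu,\qquad|\omega_{\rm r}-\omega_m|\le1,\qquad0<\nu\le\gamma_m^{1/2}.
$$

Put $k=k(\omega_{\rm r})$. Then $m\eqsim k$, $\varpi\eqsim k^{1/2}$, and $|\omega|\eqsim k^{3/2}$. For every fixed $C$, we have $\gamma_m\le e^{-Ck}$ once $\rho$ is small.

*Step 1: reduction to a scalar equation.* System (3.2) is equivalent to

$$
\mathcal D(\omega)a=Ta,\qquad T=\varpi\big(\mathcal K+\mathcal B\mathcal R(\omega)\mathcal B^*\big).
$$

Lemmas 3.2 and 3.3 give $\|T\|_{L^2\to H^2}\lesssim\varpi$ and $\|Te_m\|_{L^2}\lesssim\varpi\gamma_m$.

For $n\ne0,m$, we have $|\omega-\omega_n|\ge\frac12\Omega|m-n|$. On the orthogonal complement of $e_m$, it follows that

$$
\|\mathcal D^{-1}\|_{H^2\to L^2}\lesssim\frac1{m\Omega},\qquad\|\mathcal D^{-1}\|_{L^2\to L^2}\lesssim\frac m\Omega .
$$

Write $a=e_m+a^\perp$. A Neumann series solves the projection of the equation onto that complement, with $\|a^\perp\|_{L^2}\lesssim m\gamma_m$. What remains is

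$$
\omega=\omega_m+E(\omega),\qquad E(\omega)=m\langle Ta,e_m\rangle,\tag{3.8}
$$

where $E$ is continuous and $|E|\le k^C\gamma_m$.

Let $F=\mathcal B^*a$, and let $U=(y,\phi)$ be given by Lemma 3.3. Then $\|F\|_{L^2_+}+\|\phi\|_{L^2_-}\le k^C\gamma_m$. Since $\mathcal K$ is symmetric and $\langle Ta,a\rangle=E/m+\langle\mathcal Da^\perp,a^\perp\rangle$,

$$
\operatorname{Im}E=m\varpi\operatorname{Im}\langle\phi,F\rangle+O(k^C\nu\gamma_m^2).\tag{3.9}
$$

*Step 2: positivity of the radiated energy.* By (3.6) and Lemma 3.4(c),

$$
|\langle F,\phi_{\omega_{\rm r}}\rangle|=|\langle e_m+a^\perp,\mathcal B\phi_{\omega_{\rm r}}\rangle|\ge\tfrac12\gamma_me^{-k\delta_1}.
$$

Let $\chi_\nu=(1+i\nu\zeta)^{-1}$. As $|1-\chi_\nu|\le|\nu\zeta|^{1/10}$, we have $\|(1-\chi_\nu)\phi_{\omega_{\rm r}}\|_{L^2_-}\le\nu^{1/10}e^{o(k)}$. The lower bound therefore persists, with $\frac14$ in place of $\frac12$, for $\langle F,\chi_\nu\phi_{\omega_{\rm r}}\rangle$. Testing the equation for $U$ against $\chi_\nu U_{\omega_{\rm r}}$ gives

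$$
\langle F,\chi_\nu\phi_{\omega_{\rm r}}\rangle=\langle\phi,\chi_\nu F_{\omega_{\rm r}}\rangle+\big\langle U,([H,\chi_\nu]+i\nu\mathcal J\chi_\nu)U_{\omega_{\rm r}}\big\rangle .
$$

By Lemma 3.4(b), the first term on the right is $O(k^C\gamma_me^{-k\delta_2})$, which is negligible. For the second, note that $\|\chi_\nu\|_{L^2}\lesssim\nu^{-1/2}$ and $|\chi_\nu'|+|\chi_\nu''|\lesssim\nu|\chi_\nu|$. Also,

$$
[G_0,\chi_\nu]=-\nu\chi_\nu G_0'(D)\chi_\nu,
$$

where the derivative $G_0'$ of the symbol is bounded. The second term is thus at most $e^{o(k)}\nu^{1/2}\|U\|_{L^2}$. We conclude that

$$
\nu\|U\|^2_{L^2}\ge\gamma_m^2e^{-2k\delta_1-o(k)}.
$$

By (3.3), the left side is at most $C\omega_{\rm r}\operatorname{Im}\langle\phi,F\rangle+k^C\nu\gamma_m^2$. Combining this with (3.9) yields

$$
\gamma_m^2e^{-2k\delta_2}\le\operatorname{Im}E(\omega)\le k^C\gamma_m^2.\tag{3.10}
$$

*Step 3: conclusion.* The map $\omega\mapsto\omega_m+E(\omega)$ sends the rectangle

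$$
\{|\omega_{\rm r}-\omega_m|\le1,\ \gamma_m^2e^{-2k\delta_2}\le\nu\le\gamma_m^{1/2}\}
$$

into itself. Brouwer's theorem gives a solution $\omega$ of (3.8). The corresponding $a$ is nonzero, and it is smooth because $T$ is smoothing. Thus $(\varpi U,a)$ solves (3.2), and $\lambda_m=-i\omega$ is an eigenvalue of $L$. The bounds on $\lambda_m$ follow from (3.10). ∎

## 4. Nonlinear instability

We now fix $\rho$ and write $\|\cdot\|_j$ for the norm of $\mathbb X^j$. The argument uses Grenier's approximate solutions [6], which Rousset and Tzvetkov [16] applied to water waves. The loss of derivatives is handled by Kato's device of differentiating the equation in time [9]. See [18] for a general theory of unstable manifolds for capillary waves.

### 4.1. Linearized energy estimate

**Lemma 4.1** (Energy estimate). *For $u$ in a small ball of $\mathbb X^2$, there are uniformly equivalent inner products $(\cdot,\cdot)_u$ on $\mathbb X^0$, Lipschitz in $u$ with respect to $\|\cdot\|_1$, such that*

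$$
|(\mathscr F'(u)\dot u,\dot u)_u|\le C\|\dot u\|_0^2\qquad\text{for all real }\dot u\in\mathbb X^1.
$$

*Proof.* The variation of $\Phi$ is the harmonic extension of the good unknown $\dot\psi=\dot\varphi-B\dot\eta$. This gives the usual formula for the shape derivative of $G(\eta)$; see [11, Chapter 3]. Put $\mathsf V=v_1|_{\mathscr S_t}$ and $\mathsf P=\sigma\langle\eta'\rangle^{-3}$. Differentiating (3.1), we find that, modulo operators bounded on $\mathbb X^0$,

$$
\begin{aligned}
\mathscr F_1'\dot u&\equiv G(\eta)\dot\psi-\mathsf V\dot\eta',\\
\mathscr F_2'\dot u-B\mathscr F_1'\dot u&\equiv(\mathsf P\dot\eta')'-\mathsf V\dot\psi',\\
\mathscr F_3'\dot u&\equiv-\Omega_u\partial_\theta\dot a .
\end{aligned}
$$

Here $\Omega_u=\partial_I\Psi|_{\partial\mathscr V_a}\in H^2$ by Lemma 2.1. In the last line we used that the single layer potential on an $H^3$ curve maps $H^1$ to $H^2$. Indeed, its kernel differs from that of the circle by an element of $H^2(\mathbb T^2)$.

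Define

$$
(\dot u,\dot u)_u=\int\big(\mathsf P\dot\eta'^2+\dot\eta^2+\dot\psi G(\eta)\dot\psi\big)\,dx_1+\|\dot\psi\|^2_{H^{-1}}+\|\dot a\|^2_{H^1}.
$$

Equivalence and Lipschitz dependence follow from Dirichlet's principle. In $(\mathscr F'(u)\dot u,\dot u)_u$, the two terms pairing $G(\eta)\dot\psi$ with $(\mathsf P\dot\eta')'$ cancel. All others are bounded after an integration by parts, except for $\int\mathsf V\dot\psi'G(\eta)\dot\psi$.

To treat that term, extend $\mathsf V(1,\eta')$ to a Lipschitz field $\mathbf Y$ supported near the surface. Rellich's identity gives

$$
\int\mathsf V\dot\psi'G(\eta)\dot\psi\,dx_1=\int_{\mathscr D_t}\Big(\nabla\dot\Phi\cdot(\nabla\mathbf Y)\nabla\dot\Phi-\tfrac12(\nabla\cdot\mathbf Y)|\nabla\dot\Phi|^2\Big)dx,
$$

which is $O(\|\dot\psi\|^2_{H^{1/2}})$. ∎

Fix a large real $\lambda_0$. By Lemmas 3.1 and 4.1, $L-\lambda_0\colon\mathbb X^{j+1}\to\mathbb X^j$ is invertible. Hence so is $\mathscr F'(u)-\lambda_0\colon\mathbb X^1\to\mathbb X^0$ for small $u$. By the Lumer–Phillips theorem, $\mathscr F'(u)$ generates a semigroup that is quasi-contractive for $(\cdot,\cdot)_u$.

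We use the following form of Kato's linear theorem [8], [15, Sections 5.4–5.5]. Suppose that $\mathcal A(t)$ are generators with common domain $\mathbb X^1$ and depend on $t$ in a $C^1$ manner. Suppose also that they are uniformly quasi-contractive for equivalent norms that are Lipschitz in $t$. Then they generate an evolution system $\mathcal U(t,t')$ on $\mathbb X^0$ and $\mathbb X^1$. Duhamel's formula gives solutions in $C(\mathbb X^1)\cap C^1(\mathbb X^0)$ for forcing in $C(\mathbb X^1)$.

This applies to $\mathcal A(t)=\mathscr F'(u(t))$ whenever $u\in C^1(\mathbb X^1)$ is small in $\mathbb X^2$ and $\|\partial_tu\|_1\le C$. We obtain, with uniform constants,

$$
\|\mathcal U(t,t')\|_{\mathbb X^j\to\mathbb X^j}\le C_0e^{C_0(t-t')},\qquad j=0,1,\quad t\ge t'.\tag{4.1}
$$

The case $j=1$ follows from the case $j=0$ by conjugating with $\mathcal A(t)-\lambda_0$.

### 4.2. Proof of nonlinear instability

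*Proof of Theorem 1.3. Step 1: an approximate solution.* By Theorem 1.2 and Lemma 4.1, the supremum of the real parts of the eigenvalues of $L$ is positive and finite. Choose an eigenvalue $\lambda$ whose real part $\alpha$ exceeds half of this supremum. Let $u_{10}$ be an eigenvector, taken real if $\lambda$ is real.

By Lemma 3.1, $L-j\lambda-l\bar\lambda$ is invertible whenever $j+l\ge2$. For any $n$, Taylor expansion of $\mathscr F$ therefore determines smooth coefficients $u_{jl}=\overline{u_{lj}}$ such that

$$
u_{\rm app}=\sum_{1\le j+l\le n}e^{(j\lambda+l\bar\lambda)t}u_{jl}
$$

satisfies $\|\partial_tu_{\rm app}-\mathscr F(u_{\rm app})\|_2=O(e^{(n+1)\alpha t})$ as $t\to-\infty$.

*Step 2: an exact solution.* The map $u\mapsto v=\mathscr F(u)-\lambda_0u$ is a local diffeomorphism $\mathbb X^{j+1}\to\mathbb X^j$ for $j=0,1$. In the variable $v$, equation (3.1) becomes

$$
\partial_tv=(\mathscr F'(u)-\lambda_0)(v+\lambda_0u)=:\mathcal A(v)v+\mathcal G(v),\qquad\mathcal A(v)=\mathscr F'(u).
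$$

For $j=0,1$, the maps $\mathcal A\colon\mathbb X^j\to\operatorname{Lin}(\mathbb X^{j+1};\mathbb X^j)$ and $\mathcal G\colon\mathbb X^j\to\mathbb X^j$ are smooth near $0$. Writing $v=v_{\rm app}+\tilde v$, we must solve

$$
\partial_t\tilde v=\mathcal A(v_{\rm app}+\tilde v)\tilde v+\mathcal H(t,\tilde v).
$$

For small $\tilde v$ and $t\le t_n$, with $t_n$ sufficiently negative, $\mathcal H$ is Lipschitz in $\tilde v$ on $\mathbb X^0$ and

$$
\|\mathcal H(t,\tilde v)\|_1\le C\|\tilde v\|_1+e^{n\alpha t}.
$$

Both $C$ and the Lipschitz constant are independent of $n$.

Consider the functions $\tilde v\in C(\mathbb X^1)\cap C^1(\mathbb X^0)$ on $(-\infty,t_n]$ with $\|\tilde v\|_1\le e^{n\alpha t}$ and $\|\partial_t\tilde v\|_0\le1$. On this set, define the map

$$
\tilde v\mapsto\int_{-\infty}^t\mathcal U(t,t')\mathcal H(t',\tilde v(t'))\,dt',
$$

where $\mathcal U$ is generated by $\mathcal A(v_{\rm app}+\tilde v)$. By (4.1), integration gains a factor $C/(n\alpha-C_0)$. Take $n$ large and then $t_n$ very negative. The map then preserves the set, and it is a contraction for the norm $\sup_te^{-n\alpha t}\|\tilde v(t)\|_0$.

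The iterates converge in this norm. Their limit obeys the same $\mathbb X^1$ bound, is Lipschitz in $\mathbb X^0$, and solves the equation. Since $\mathscr F'(u)-\lambda_0$ is injective, the corresponding $u$ solves (3.1). It satisfies

$$
u(t)=2\operatorname{Re}(e^{\lambda t}u_{10})+O(e^{2\alpha t})\quad\text{in }\mathbb X^2=H^4\times H^{7/2}\times\mathring H^3.\tag{4.2}
$$

*Step 3: the patch changes shape.* Suppose that $\mathscr V_t=\mathscr V+\mathbf s(t)$ for all $t\le t_n$. The field $\mathbf v-\mathbf u(\cdot-\mathbf s)$ is then divergence and curl free, and its normal component on $\partial\mathscr V_t$ is that of $\mathbf s'(t)$. It therefore equals $\mathbf s'(t)$ in the patch and, by analytic continuation, out to infinity. There it vanishes, so $\mathbf s\equiv0$ and $\mathbf v\equiv\mathbf u$.

By (4.2), the eigenvector then has $a=0$ and $\phi=0$, and (3.2) reduces to

$$
-(Py')'+Ay=0,\qquad\lambda y+(Vy)'=0.
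$$

A nonzero $L^2$ solution of the first equation has $y'/y\to\mp\sqrt{g/\sigma}$ as $\zeta\to\pm\infty$. The second equation then gives $\lambda=\mp c\sqrt{g/\sigma}$ for both signs. This forces $\lambda=0$, a contradiction.

Hence at some time the patch is not a translate of $\mathscr V$, and its distance in measure from the set of translates is positive. Relabeling that time as $t=0$ completes the proof. ∎
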